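\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Nonexistence for Leray's problem]{Stationary Navier-Stokes equations in distorted pipes: Leray's problem has in general no solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

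\begin{abstract}
We study the stationary Navier-Stokes equations subject to no slip on smooth three-dimensional domains with two cylindrical ends. Leray's problem asks for a solution of prescribed flux which tends to the Poiseuille flow in each end. It is known to be solvable for small flux. We prove that for large flux the answer is negative: there is a smooth pipe, with circular inlet and simply connected outlet, in which no solution exists for any sufficiently large flux. On the linear level, we compute the Fredholm index of the problem for large flux and construct outlets for which it is negative. On the nonlinear level, we show that a negative index excludes all solutions after a generic small deformation of the wall. It also follows that some straight pipes carry bounded stationary flows other than the Poiseuille flow.
\end{abstract}

\maketitle

\section{Introduction}

Can a viscous fluid pass steadily through a distorted pipe at any prescribed rate and be parallel far upstream and far downstream? This question of Leray is one of the oldest on the Navier-Stokes equations in domains with noncompact boundary, see \cite[Chapters~VI and XIII]{Gal11}. We show that the answer is no. The system in question reads
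\begin{equation}\label{eq:Leray}
\left\{
\begin{array}{rll}
-\Delta u+(u\cdot\nabla)u+\nabla p&=0&\text{in }\Omega\\
\Div u&=0&\text{in }\Omega\\
u&=0&\text{on }\partial\Omega\\
u-u_\pm&\to0&\text{as }x_3\to\pm\infty\text{ in }\Omega_\pm .
\end{array}\right.
\end{equation}
Here $\Omega\subset\RR^3$ is a smooth domain which, up to a bounded set, consists of two half cylinders $\Omega_\pm$ with simply connected cross-sections $\Sigma_\pm$, and $u_\pm$ are the Poiseuille flows of a given flux $\Phi$.

For the Stokes equations it is well understood that the geometry at infinity can decide on solvability. Geissert, Heck, Hieber and Sawada \cite{GHHS12} obtained well-posedness in $L_q$ on uniformly smooth domains from the Helmholtz decomposition. Hobus and Saal \cite{HoS20} treated partial slip on domains where this decomposition fails; see also Kunstmann \cite{Kun25}. In particular, they showed that on certain smoothed sectors the resolvent problem is not solvable for all data, because its range has codimension one. Their work is our starting point. We find a defect of the same kind in pipes and for no slip. It is now caused by inertia, and it obstructs the full nonlinear problem in the absence of any force.

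Problem \eqref{eq:Leray} was solved for small $|\Phi|$ by Amick \cite{Ami77}. Ladyzhenskaya and Solonnikov \cite{LS80} constructed, for every flux, a solution of the first three equations with uniformly bounded local Dirichlet integrals. They proved the fourth condition for small flux. For larger flux, the linearization has been studied by Rabier \cite{Rab02} in the plane channel and by Wang and Xie \cite{WX22} for axisymmetric flows in the circular pipe. These works establish invertibility in special geometries. To our knowledge, no pipe was known in which \eqref{eq:Leray} fails to have a solution. (The flux problem in bounded domains treated in \cite{KPR15} also bears Leray's name, but is a different question.)

Our results are as follows. With every cross-section $\Sigma$ we associate an integer $n(\Sigma)\ge0$. For large flux the linearization of \eqref{eq:Leray} is a Fredholm operator of index $n(\Sigma_-)-n(\Sigma_+)$ (Theorem~\ref{thm:index}). The number $n(\Sigma)$ can be arbitrarily large (Theorem~\ref{thm:chain}); the relevant cross-sections are long chains of nearly circular ellipses joined by narrow necks. If the index is at most $-2$, then after a generic deformation of an arbitrarily small piece of the wall, \eqref{eq:Leray} has no solution for any large flux (Theorems~\ref{thm:main} and \ref{thm:generic}). As a consequence, the Poiseuille flow is in general not unique among the bounded stationary flows of given flux in a straight pipe (Theorem~\ref{thm:straight}).

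\begin{remark}
The inlet is arbitrary, but the outlet has to be constructed, and the deformation is obtained from Baire's theorem. The index vanishes if $\Sigma_-=\Sigma_+$. That special case, the case of a circular outlet, and the planar problem are not decided here.
\end{remark}

The paper is organized as follows. Section~\ref{sec:basics} introduces a spectral problem on the cross-section. Its two parameters are the squared wave number $m$ and the product $\zeta$ of spatial exponent and Reynolds number, and the main point is to let them vary independently. The results are stated in Sections~\ref{sec:linear} and \ref{sec:nonlinear}, and Section~\ref{sec:tools} collects tools. In Section~\ref{sec:large} we exclude large eigenvalues $\zeta$ in the right half plane. This leads to a pressure equation on the wall, of a type known from the formal asymptotics of Smith \cite{Smi79} and Hall and Smith \cite{HaS91}. In Section~\ref{sec:chain} we produce small eigenvalues in the right half plane. The argument principle then gives the index in Section~\ref{sec:index}. That such indices count spatial eigenvalues is a familiar principle, see \cite{SS08}. Section~\ref{sec:generic} treats generic walls by the method of Henry \cite{Hen05}. In three dimensions the first variation of the wall does not suffice, a difficulty also met in \cite{CKL16} for Stokes eigenvalues. The proofs are completed in Section~\ref{sec:final}.

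\section{Basic assumptions and notation}\label{sec:basics}

We write $H^k=W^k_2$ and $\|\cdot\|$ for the $L_2$-norm. The outer unit normal is $\nu$, and $C$ denotes constants that may change from line to line.

A \emph{cross-section} is a bounded, simply connected $C^\infty$-domain $\Sigma\subset\RR^2$. Let $U$ solve $-\Delta U=1$ in $\Sigma$, $U=0$ on $\partial\Sigma$. By Hopf's lemma $U$ is comparable to the distance to $\partial\Sigma$. The Poiseuille flow of flux $\Phi$ in $\Sigma\times\RR$ is $GUe_3$ with $G=\Phi/\int_\Sigma U$.

A \emph{pipe} is a $C^\infty$-domain $\Omega\subset\RR^3$ which is the union of a bounded set and two disjoint half cylinders $\Omega_\pm=\Sigma_\pm\times\RR_\pm$, each written in its own Cartesian coordinates. We call the cross-sections $\Sigma_-$ and $\Sigma_+$ \emph{inlet} and \emph{outlet}. Any two cross-sections are isotopic, so they are the inlet and outlet of a pipe diffeomorphic to a cylinder. Put
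\[
\cV=\{y\in H^1_0(\Omega)^3:\Div y=0\},\qquad X=\cV\cap H^2(\Omega)^3 .
\]
We use the following standard facts, see \cite[Chapters~IV, VI]{Gal11}. Fields in $\cV$ have zero flux, and $C^\infty_{c,\sigma}(\Omega)$ is dense in $\cV$. The solution operator $\cS$ of the stationary Stokes system maps $L_2(\Omega)^3$ boundedly to $X$, and $L_{2,\sigma}(\Omega)$ isomorphically onto $X$. There is a smooth solenoidal field $a$, vanishing on $\partial\Omega$, which equals the Poiseuille flows of flux one outside a bounded set.

\begin{definition}\label{def:sol}
A \emph{solution of Leray's problem} is a weak solution $u\in H^1_{\rm loc}(\overline\Omega)^3$ of the first three equations in \eqref{eq:Leray} such that $\sup_{\Sigma_\pm}|u(\cdot,x_3)-u_\pm|\to0$ as $x_3\to\pm\infty$.
\end{definition}

Weak solutions are smooth up to the boundary. By local regularity the definition includes all weak solutions in $\Phi a+\cV$, the class used in \cite{Ami77,Gal11}. No rate of convergence is required.

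For $u\in\Phi a+X$ we set $\cB_uy=(u\cdot\nabla)y+(y\cdot\nabla)u$ and, with the orthogonal Helmholtz projection $\mathbb P$,
\[
L_u=\mathbb P(-\Delta+\cB_u):X\longrightarrow L_{2,\sigma}(\Omega).
\]

Consider a perturbation $(v,v_3)e^{ikx_3}$ of $GUe_3$, where $v:\Sigma\to\CC^2$ and $k\ne0$. With $\sigma=ikv_3$, $m=k^2$ and $\zeta=ikG$ the linearized equations become
\begin{equation}\label{eq:spec}
\left\{
\begin{array}{rll}
(\zeta U+m-\Delta)v+\nabla p&=f&\text{in }\Sigma\\
(\zeta U+m-\Delta)\sigma+\zeta v\cdot\nabla U-mp-c&=h&\text{in }\Sigma\\
\Div v+\sigma&=0&\text{in }\Sigma\\
(v,\sigma)&=0&\text{on }\partial\Sigma .
\end{array}\right.
\end{equation}
Here the pressure is written as $p+c/m$ with $\int_\Sigma p=0$ and an unknown constant $c$. From now on we admit all $\zeta\in\CC$ and $m\ge0$.

For $\zeta=0$ the system defines an isomorphism from $H^1_0(\Sigma)^3\times\{p\in L_2:\int p=0\}\times\CC$ onto $H^{-1}(\Sigma)^3\times L_2(\Sigma)$. Indeed, for $m>0$ it is the Fourier transformed Stokes system. For $m=0$ one first finds $(\sigma,c)$ from the second equation and the mean value of the third, and then solves a planar Stokes system. Let $R(m)(f,h)=(v,\sigma)$ be the solution operator for $\zeta=0$, and define
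\[
T(m)(f,h)=(Uv,\;U\sigma+v\cdot\nabla U).
\]
The embedding $H^1_0(\Sigma)\subset L_2(\Sigma)$ belongs to the Schatten class $\mathfrak S_3$. Hence $T(m)\in\mathfrak S_3(L_2(\Sigma)^3)$ depends holomorphically on $m$ near $[0,\infty)$. Using the regularized determinant \cite[Chapter~9]{Sim05} we put
\[
D(\zeta,m)={\det}_3\big(I+\zeta T(m)\big).
\]
This function is holomorphic, $D(0,m)=1$, and $D(\bar\zeta,m)=\overline{D(\zeta,m)}$ for $m\ge0$. By the Fredholm alternative, $D(\zeta,m)=0$ if and only if the homogeneous system \eqref{eq:spec} has a nontrivial solution, and also if and only if \eqref{eq:spec} is unsolvable for some $(f,h)\in L_2$.

\begin{lemma}\label{lem:symbol}
\begin{enumerate}[\upshape(i)]
\item $D(\zeta,m)\to1$ as $|\zeta|m^{-2/3}\to0$, $m\ge1$.
\item For $\Omega=\Sigma\times\RR$ and $u=GUe_3$ the operator $\cB_u\cS$ is a Fourier multiplier on $L_2(\RR,L_2(\Sigma)^3)$. Its symbol $M:\RR\to\mathfrak S_3$ is continuous, vanishes at infinity, and satisfies ${\det}_3(I+M(k))=D(ikG,k^2)$.
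\end{enumerate}
\end{lemma}

\begin{proof}
With $J_k=\operatorname{diag}(1,1,ik)$ the symbol of $\cS$ is $S(k)=J_k^{-1}R(k^2)J_k$. It is continuous at $k=0$, since the block $f\mapsto\sigma$ of $R(m)$ vanishes for $m=0$. The variational characterization gives $0\le S(k)\le(m-\Delta_{\rm D})^{-1}$, where $\Delta_{\rm D}$ is the Dirichlet Laplacian. Thus $\|S(k)\|_{\mathfrak S_3}\le Cm^{-2/3}$ by Weyl's law. Both assertions now follow from
\[
J_k^{-1}T(k^2)J_k=\big(U+(ik)^{-1}e_3\nabla U^T\big)S(k),\qquad M(k)=ikG\,J_k^{-1}T(k^2)J_k.\qedhere
\]
\end{proof}

\begin{definition}
The pair $(\Sigma,\Phi)$ is \emph{nonresonant} if $D(ikG,k^2)\ne0$ for all $k\in\RR$. In that case $\wind(\Sigma,\Phi)$ denotes the winding number of $k\mapsto D(ikG,k^2)$ about $0$.
\end{definition}

Since $M$ is proportional to $G$, every pair with small flux is nonresonant and has winding number zero.

\section{Main results for the linearized problems}\label{sec:linear}

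The first result bounds the eigenvalues in the right half plane, uniformly in the wave number.

\begin{theorem}\label{thm:large}
For every cross-section $\Sigma$ there is $K>0$ such that $D(\zeta,m)\ne0$ whenever $\Real\zeta\ge0$, $|\zeta|\ge K$ and $m\ge0$.
\end{theorem}

The second one shows that such eigenvalues occur.

\begin{theorem}\label{thm:chain}
For every $l\in\mathbb N$ there is a cross-section for which $D(\cdot,0)$ has at least $l$ zeros with positive real part.
\end{theorem}

These zeros determine the index for large flux.

\begin{theorem}\label{thm:index}
\begin{enumerate}[\upshape(i)]
\item Let $\Omega$ be a pipe and let $(\Sigma_\pm,\Phi)$ be nonresonant. Then for every $u\in\Phi a+X$ the operator $L_u$ is Fredholm, both from $X$ to $L_{2,\sigma}(\Omega)$ and from $\cV$ to $\cV'$, and
\[
\ind L_u=\wind(\Sigma_+,\Phi)-\wind(\Sigma_-,\Phi).
\]
\item For every cross-section $\Sigma$ there are $\Phi_\Sigma>0$ and $n(\Sigma)\in\mathbb N_0$ such that, for all $\Phi>\Phi_\Sigma$, the pair $(\Sigma,\Phi)$ is nonresonant and $\wind(\Sigma,\Phi)=-n(\Sigma)$. The number of zeros of $D(\cdot,0)$ with positive real part is at most $n(\Sigma)$.
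\end{enumerate}
\end{theorem}

\section{Main results for the nonlinear problem}\label{sec:nonlinear}

Let $\Omega$ be a pipe and $B$ an open ball that meets $\partial\Omega$. Let $Y$ be the Fr\'echet space of smooth vector fields on $\RR^3$ supported in $\overline B$, and $Y_1=\{\xi\in Y:\|\nabla\xi\|_\infty<1/2\}$. For $\xi\in Y_1$ the domain
\[
\Omega_\xi=(I+\xi)(\Omega)
\]
is a pipe with the same inlet and outlet as $\Omega$. Recall that the complement of a meager subset of $Y_1$ is dense. In particular, it contains fields that are arbitrarily small in $C^\infty$.

\begin{theorem}\label{thm:main}
Let $\Sigma_-$ be any cross-section, for instance a disc. There exist a cross-section $\Sigma_+$ and $\Phi_0>0$ with the following property. Let $\Omega$ be a pipe with inlet $\Sigma_-$ and outlet $\Sigma_+$, and let $B$ be as above. Then, for all $\xi\in Y_1$ outside a meager set, Leray's problem in $\Omega_\xi$ has no solution for any flux $\Phi>\Phi_0$.
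\end{theorem}

This rests on the following criterion.

\begin{theorem}\label{thm:generic}
Let $\Omega$ be a pipe and $\mathcal I\subset(0,\infty)$ an open interval. Suppose that for all $\Phi\in\mathcal I$ the pairs $(\Sigma_\pm,\Phi)$ are nonresonant and $\wind(\Sigma_+,\Phi)-\wind(\Sigma_-,\Phi)\le-2$. Then the set of $\xi\in Y_1$ such that Leray's problem in $\Omega_\xi$ is solvable for some $\Phi\in\mathcal I$ is meager.
\end{theorem}

Finally, we state the consequence for straight pipes.

\begin{theorem}\label{thm:straight}
Let $n(\Sigma)\ge2$ and $\Phi>\Phi_\Sigma$. Then the stationary Navier-Stokes equations in $\Sigma\times\RR$, subject to no slip, have a smooth bounded solution of flux $\Phi$ which is not the Poiseuille flow.
\end{theorem}

\section{Preliminary tools for the proofs}\label{sec:tools}

Local estimates up to the boundary for the stationary Stokes system are used without further notice. Let $\mathcal R$ be the Bogovski\u{\i} operator of a cross-section. Let $y$ be a solenoidal field of zero flux in a (half) cylinder which vanishes on the wall. For $\omega=\omega(x_3)$ we define the solenoidal cut-off
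\begin{equation}\label{eq:cut}
\Lambda_\omega y=\omega y-\omega'\,(\mathcal Ry_3,0).
\end{equation}
On every cross-section, the $L_2$-norms of the last term and of its gradient are at most $C(|\omega'|+|\omega''|)$ times the $L_2$-norm of $(y,\nabla y)$.

On a cross-section we write $A=m-\Delta$ and $\nabla_my=(\nabla y,\sqrt m\,y)$. The following estimates hold for smooth functions, uniformly in $m\ge0$:
\begin{align}
\|\nabla y\|+\|\nabla_m\nabla y\|&\le C\|Ay\|&&\text{if }y\in H^1_0,\label{eq:Dir}\\
\|\nabla_m\nabla p\|&\le C\|(Ap,p,g,\nabla_mg)\|&&\text{if }\partial_\nu p=g\text{ on }\partial\Sigma,\label{eq:Neu}\\
\|A\varphi\|+\|\nabla_mA\varphi\|&\le C\sup_{\phi\in H^1_0,\ \|\nabla_m\phi\|\le1}\Big|\int\phi\,A^2\varphi\Big|&&\text{if }\varphi\in H^2_0.\label{eq:bih}
\end{align}
The first two are the usual Dirichlet and Neumann resolvent estimates; for the latter see, e.g., \cite[Appendix~A]{HoS20}. The third follows from the energy estimate and the local $H^{-1}$-$H^3$-estimate for the biharmonic Dirichlet problem, applied to $\varphi e^{i\sqrt m\,x_3}$ in $\Sigma\times\RR$. We also use Hardy's inequality $\|y/U\|\le C\|\nabla y\|$ for $y\in H^1_0(\Sigma)$.

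\begin{lemma}\label{lem:airy}
Let $\Real\zeta\ge0$, $\delta=|\zeta|^{-1/3}\le1$, $m\ge0$ and $f\in H^1(\Sigma)$. The solution $y\in H^1_0(\Sigma)$ of $(\zeta U+A)y=f$ satisfies
\[
\delta^{-2}\|y\|+\delta^{-1}\|\nabla_my\|+\|Ay\|\le C\min\big\{\|f\|,\ \delta^{1/2}\|f\|^{1/2}\|f\|_{H^1}^{1/2}+\delta\|\nabla_mf\|\big\}
\]
with $C=C(\Sigma)$.
\end{lemma}

\begin{proof}
We have $\alpha+|\zeta|\beta\le\sqrt2|\alpha+\zeta\beta|$ for $\alpha,\beta\ge0$. Hardy's inequality gives $\delta^{-2}\|y\|^2\le C\|\nabla y\|^2+\delta^{-3}\int U|y|^2$. Testing with $\bar y$ and $A\bar y$ therefore yields
\begin{equation}\label{eq:twotests}
\delta^{-2}\|y\|^2+\|\nabla_my\|^2\le C\|f\|\|y\|,\qquad
\|Ay\|^2\le C\Big|\int fA\bar y\Big|+C\delta^{-3}\|y\|\|\nabla y\|.
\end{equation}
This proves the bound by $C\|f\|$ for all $f\in L_2$. In particular $\|Uy\|\le C\delta^3\|f\|$. The same holds for $\bar\zeta$, so duality gives $\|y\|\le C\delta^3\|f/U\|$.

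If $f\in H^1_0$, it follows that $\|y\|\le C\delta^3\|\nabla f\|$. By \eqref{eq:twotests} we then have $\|Ay\|^2\le C\|\nabla_mf\|\|\nabla_my\|$. Since $\|\nabla_my\|^2\le\|y\|\|Ay\|$, the left-hand side of the assertion is at most $C\delta\|\nabla_mf\|$ in this case.

For general $f$ we write $f=(1-\vartheta)f+\vartheta f$ with $\vartheta=\min\{1,U/\delta\}$. We apply the two bounds to the two summands and use the trace inequality $\|f\|^2_{L_2(U<\delta)}\le C\delta\|f\|\|f\|_{H^1}$.
\end{proof}

\begin{lemma}\label{lem:uc}
Let $w$, $q$, a vector field $b$ and a matrix field $B_0$ be smooth on $\overline\Omega$, and let $-\Delta w+(b\cdot\nabla)w+B_0w+\nabla q=0$, $\Div w=0$. If $w$, $\partial_\nu w$ and $\partial_\nu^2w$ vanish on a nonempty open subset of $\partial\Omega$, then $w=0$.
\end{lemma}

\begin{proof}
On that subset $\nabla q=0$, so we may assume $q=0$ on a smaller one. Extending $(w,q)$ by zero across it, and the coefficients smoothly, we get a solution in a larger domain. It is smooth by interior regularity. The pair $Z=(w,\operatorname{curl}w)$ locally satisfies $|\Delta Z|\le C(|Z|+|\nabla Z|)$ and vanishes on an open set. By Aronszajn's theorem \cite{Aro57} it vanishes identically.
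\end{proof}

The last tool is a variant of the transversality theorem in \cite[Chapter~5]{Hen05}. Let $\overline Y$ be the closure of $Y$ in $C^4$.

\begin{lemma}\label{lem:meager}
Let $\mathcal X$ be a separable Hilbert space, and let $F$ be a $C^1$-map from an open subset of $\mathcal X\times\RR\times\overline Y$ to a Banach space. Call a zero $(x,\Phi,\xi)$ with $\xi\in Y$ \emph{overdetermined} if, at this point, $D_xF$ has closed range and a kernel of finite dimension $l$, and
\[
\mathcal A=\{\dot\xi\in Y: D_\xi F\,\dot\xi\in\operatorname{range}D_xF\}
\]
has codimension at least $l+2$ in $Y$. Then the $\xi$-components of the overdetermined zeros form a meager subset of $Y$.
\end{lemma}

\begin{proof}
Fix such a zero. Choose a subspace $Y_0\subset Y$ of dimension $l+2$ with $Y_0\cap\mathcal A=\{0\}$. Let $\Pi$ be a bounded projection in $\overline Y$ with kernel $Y_0$, and $\pi$ the orthogonal projection onto $\ker D_xF$. The derivative of $(x,\Phi,\xi)\mapsto(F,\pi x,\Phi,\Pi\xi)$ is injective and bounded below up to a term of finite rank. Hence it is bounded below. So any two zeros in a small closed ball about the given one satisfy
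\[
\|x-x'\|+\|\xi-\xi'\|\le C\big(\|\pi(x-x')\|+|\Phi-\Phi'|+\|\Pi(\xi-\xi')\|\big).
\]
As $(\pi x,\Phi)$ varies in a compact set, the set of $\xi$-components of these zeros is closed. It meets every plane $\xi+Y_0$ in a Lipschitz image of a subset of $\RR^{l+1}$, which is a null set. Its intersection with $Y$ is therefore nowhere dense in $Y$. By separability, countably many such balls cover all overdetermined zeros.
\end{proof}

\section{Large spectral parameter: Proof of Theorem~\ref{thm:large}}\label{sec:large}

Suppose the assertion is false. Then there is a sequence of nontrivial solutions of the homogeneous system \eqref{eq:spec} with $\Real\zeta\ge0$ and $\delta=|\zeta|^{-1/3}\to0$. We suppress the index. These solutions are smooth on $\overline\Sigma$. Put
\[
W=\zeta\,v\cdot\nabla U.
\]
Since $\nabla p=0$ would force the solution to be trivial, we may normalize $\|W\|+\|\nabla p\|=1$.

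\emph{Step 1: Equations for $W$.}
On $\partial\Sigma$ we have $v=0$ and $\nu\cdot\partial_\nu v=\Div v=0$. Hence $W\in H^2_0(\Sigma)$. We take the divergence of the first equation in \eqref{eq:spec}, and we also multiply that equation by $\nabla U$. Using the second equation and $\Delta\nabla U=0$, we obtain
\begin{gather}
Ap=2W-c,\label{eq:p}\\
\nabla U\cdot\nabla p+UW=-\nabla U\cdot Av=-\zeta^{-1}AW-2\nabla^2U:\nabla v.\label{eq:normal}
\end{gather}
Applying $A$ to \eqref{eq:normal} gives an equation of Orr-Sommerfeld type,
\begin{equation}\label{eq:OS}
\zeta^{-1}A^2W+A(UW)+2\nabla U\cdot\nabla W=r,\qquad r=2\nabla^2U:\nabla^2p-2A(\nabla^2U:\nabla v).
\end{equation}

\emph{Step 2: Uniform bounds.}
We set
\begin{gather*}
P=1+\|\nabla_m\nabla p\|,\qquad N=P^{1/2}+\delta^{1/2}P,\\
Q=\int U|\nabla_mW|^2+\|W\|^2,\qquad E=\delta\|\nabla_mW\|^2 .
\end{gather*}
Lemma~\ref{lem:airy} yields
\begin{equation}\label{eq:v}
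\delta^{-2}\|v\|+\delta^{-1}\|\nabla v\|+\|Av\|\le C\min\{1,\delta^{1/2}N\}.
\end{equation}
Together with \eqref{eq:Dir} this shows, for $\phi\in H^1_0(\Sigma)$, that
\begin{equation}\label{eq:r}
\Big|\int r\phi\Big|\le C\min\big\{\|\nabla_m\phi\|,\ P\|\phi\|+\delta^{1/2}N\|\nabla_m\phi\|\big\}.
\end{equation}
We test \eqref{eq:OS} with $\overline W$ and take real parts. Since $\Real\zeta^{-1}\ge0$ and $\Real\int\overline W\nabla U\cdot\nabla W=\frac12\|W\|^2$, we get
\begin{equation}\label{eq:Q}
Q\le C(P+NE^{1/2}).
\end{equation}

Next let $\chi$ be a fixed smooth function of $U/\delta$ with values in $[0,1]$, equal to one for $U\le\delta$ and to zero for $U\ge2\delta$. We test \eqref{eq:OS} with $\chi^4\overline W$. By Hardy's inequality $\|W\|_{L_2(U<2\delta)}\le C\delta\|\nabla W\|$. So the second and third term contribute at most $CE$, and the right-hand side at most $CNE^{1/2}$. In the first term we use
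\[
|A(\chi^4W)-\chi^4AW|\le C\chi^2\big(\delta^{-1}|\nabla W|+\delta^{-2}|W|\big).
\]
This gives $\delta^3\|\chi^2AW\|^2\le C(E+N^2)$. As $\chi^2W\in H^2_0$, it follows that
\begin{equation}\label{eq:cacc}
\delta^3\|\nabla\nabla_m(\chi^2W)\|^2\le\delta^3\|A(\chi^2W)\|^2\le C(E+N^2).
\end{equation}
For $0<\epsilon<1$ we split the integral defining $E$ at $U=\epsilon\delta$, and apply Hardy's inequality to $\nabla_m(\chi^2W)$. The result is $E\le C\epsilon^2(E+N^2)+Q/\epsilon$. Hence $E\le C(Q+N^2)$, and \eqref{eq:Q} implies
\begin{equation}\label{eq:QE}
Q+E\le C(P+N^2)\le C(P+\delta P^2).
\end{equation}

We now apply \eqref{eq:bih} to $\varphi=\zeta^{-1}W$. By \eqref{eq:OS} and the first bound in \eqref{eq:r} its right-hand side is at most $C(1+Q^{1/2})$. In view of \eqref{eq:normal}, \eqref{eq:Dir} and \eqref{eq:v}, $\partial_\nu p$ is then the trace of a function $g$ with $\|(g,\nabla_mg)\|\le C(1+Q^{1/2})$. Integration of \eqref{eq:p} gives the same bound for $|c|$, and \eqref{eq:Neu} yields $P^2\le C(1+Q)$. Combining this with \eqref{eq:QE}, we see that $P$, $N$, $Q$, $E$ and $c$ stay bounded as $\delta\to0$.

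\emph{Step 3: The limit in the interior.}
The weighted Hardy inequality $\int U^{-1/2}|W|^2\le CQ$ and Rellich's theorem show that the functions $W$ are precompact in $L_2(\Sigma)$. Along a subsequence, $W\to W_0$ in $L_2$ and $p\to p_0$ weakly in $H^2$, with
\begin{equation}\label{eq:nontriv}
\|W_0\|+\|\nabla p_0\|=1.
\end{equation}
Since $m\int U|W|^2+m\|\nabla p\|^2\le C$, the numbers $m$ are bounded. We may assume $m\to m_0$, $c\to c_0$ and $\zeta/|\zeta|\to\theta$. By \eqref{eq:v} we have $Av\to0$. Thus
\begin{equation}\label{eq:core}
(m_0-\Delta)p_0+c_0=2W_0,\qquad W_0=-U^{-1}\nabla U\cdot\nabla p_0 .
\end{equation}

\emph{Step 4: The limit at the wall.}
Let $s$ be the arc length on $\partial\Sigma$, extended to be constant along the gradient lines of $U$. Let $\tau$ be the unit tangent, $\lambda(s)=|\nabla U|$ on $\partial\Sigma$, and $\beta=\lambda_s/\lambda$. Near the wall $(s,U)$ are orthogonal coordinates, and
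\begin{equation}\label{eq:lap}
\Delta p=J^{-1}\partial_U(J\,\nabla U\cdot\nabla p)+J^{-1}\partial_s(J|\nabla s|^2\partial_sp),\qquad J=(|\nabla U||\nabla s|)^{-1}.
\end{equation}
We pass to the variables $(s,z)$ with $z=U/\delta$. Smooth coefficients then converge in $C^\infty_{\rm loc}$ to their boundary values. For instance, $J\to1/\lambda$ and $\delta^2A\to-\lambda^2\partial_z^2$.

By Step~2, a subsequence of $W$ converges weakly in $L_{2,\rm loc}$ to a function $\widehat W$ with $\widehat W_z\in L_2(\partial\Sigma\times\RR_+)$. By \eqref{eq:cacc} it satisfies $\widehat W=\widehat W_z=0$ at $z=0$. By \eqref{eq:v}, $\delta^{-2}v$ converges weakly to an element of $L_2(\partial\Sigma,H^1_0(\RR_+))^2$. This limit has the form $y\tau$ with a scalar $y$, because $\delta^{-2}v\cdot\nabla U=\delta^{-2}\zeta^{-1}W\to0$. The $H^2$-bound shows that $p$ and $\nabla p$ converge in $L_{2,\rm loc}$ to the traces of $p_0$ and $\nabla p_0$. Write $b=p_0|_{\partial\Sigma}$. The first equation of \eqref{eq:spec} gives in the limit
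\begin{equation}\label{eq:y}
\lambda^2y_{zz}=\theta zy+b_s,\qquad \partial_\nu p_0=0 .
\end{equation}
On $\partial\Sigma$ we have $\tau\cdot\nabla^2U\,\nabla U=\lambda\lambda_s$. Hence \eqref{eq:normal} shows that, in the sense of distributions,
\[
\delta^{-1}\nabla U\cdot\nabla p\longrightarrow-z\widehat W+\theta^{-1}\lambda^2\widehat W_{zz}-2\lambda\lambda_sy_z .
\]
We insert this into \eqref{eq:lap} and \eqref{eq:p}, and use \eqref{eq:y}. With $\mathcal L=\theta^{-1}\lambda^2\partial_z^3-z\partial_z+1$ we find
\[
\mathcal L\widehat W-2\beta\theta zy+b_{ss}-3\beta b_s=m_0b+c_0 .
\]
By \eqref{eq:y}, $\mathcal L(zy)=4zy+3\theta^{-1}b_s$. Therefore $Z=\widehat W-\frac12\beta\theta zy$ satisfies
\begin{equation}\label{eq:Z}
\mathcal LZ=-\big(b_{ss}-\tfrac32\beta b_s-m_0b-c_0\big).
\end{equation}

The right-hand side does not depend on $z$. Differentiating, we get $\lambda^2Z_{zzzz}=\theta zZ_{zz}$ for almost every $s$. Moreover $Z=Z_z=0$ at $z=0$, and $Z=o(z)$ as $z\to\infty$. Since $|\arg\theta^{1/3}|\le\pi/6$, this growth bound excludes the growing Airy solution. So $Z_{zz}$ is a multiple of $\operatorname{Ai}((\theta/\lambda^2)^{1/3}z)$. The integral of this function over $\RR_+$ is not zero, so the multiple must vanish. Thus $Z=0$, and \eqref{eq:Z} becomes
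\begin{equation}\label{eq:wall}
(\lambda^{-3/2}b_s)_s=\lambda^{-3/2}(m_0b+c_0)\quad\text{on }\partial\Sigma .
\end{equation}

\emph{Step 5: Conclusion.}
The boundary is a single closed curve. If $m_0>0$, then \eqref{eq:wall} gives $b=-c_0/m_0$. If $m_0=0$, it gives first $c_0=0$ and then that $b$ is constant. In both cases $p_1=p_0-b$ belongs to $H^2_0(\Sigma)$ by \eqref{eq:y}, and \eqref{eq:core} reads
\[
-\Div(U^{-2}\nabla p_1)+m_0U^{-2}p_1=0 .
\]
By Hardy's inequality the form $\int U^{-2}(|\nabla p_1|^2+m_0|p_1|^2)$ is continuous on $H^2_0$. We may therefore test with $\bar p_1$, which gives $p_1=0$. Then $\nabla p_0=0$ and $W_0=0$, contradicting \eqref{eq:nontriv}.\qed

\section{Long waves in a chain of ellipses: Proof of Theorem~\ref{thm:chain}}\label{sec:chain}

We work with the transposed system
\begin{equation}\label{eq:adj}
(\zeta U-\Delta)\phi=q,\qquad(\zeta U-\Delta)w+\nabla q=-\zeta\phi\nabla U,\qquad\Div w=0,
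\end{equation}
where $\phi$ and $w$ vanish on $\partial\Sigma$. Suppose it has a solution with $\phi\ne0$ and $\int\phi=0$. Multiplying \eqref{eq:spec} for $m=0$ by $(w,\phi)$, we see that $\int(f\cdot w+h\phi)=0$ is necessary for its solvability. Hence $D(\zeta,0)=0$.

Let $\Theta$ solve $-\Delta\Theta=U^2$ with zero boundary values. For small $\zeta$, formally,
\[
q=1-\tfrac12\zeta U^2+\zeta^2q_2+\dots,
\]
where $q_2$ is the Stokes pressure belonging to the force $\frac32\Theta\nabla U$. The first order term vanishes on the wall. We shall make the second order term accumulate along a chain.

\begin{lemma}\label{lem:ellipse}
There are ellipses $E$, arbitrarily close to a disc, such that the pressure of the Stokes system
\begin{equation}\label{eq:ellStokes}
-\Delta w+\nabla q=\Theta\nabla U,\quad\Div w=0\ \text{ in }E,\qquad w=0\ \text{ on }\partial E,
\end{equation}
has different values at the major and at the minor vertices.
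\end{lemma}

\begin{proof}
In polar coordinates let $t=1-r^2+\epsilon r^2\cos2\vartheta$ and $E=\{t>0\}$. Then $U=t/4$. Up to positive factors we may replace $U$ by $t$ and assume $-\Delta\Theta=t^2$. Define $g$ by $g'(t)=(1+t+t^2)/12$ and $g(0)=0$. Since $\Delta t=-4$ and $|\nabla t|^2=4(1-t)-4\epsilon r^2\cos2\vartheta+O(\epsilon^2)$, we have
\[
\Delta(\Theta-g(t))=\epsilon\big(r^2-\tfrac23r^4\big)\cos2\vartheta+O(\epsilon^2).
\]
Thus $\Theta=g(t)+\epsilon\Psi+O(\epsilon^2)$ with $\Psi=-\frac1{48}r^2(1-r^2)(3-r^2)\cos2\vartheta$. The force $g(t)\nabla t$ is the gradient of a function that is constant on $\partial E$. To first order in $\epsilon$, the remaining part of the pressure is that of the force $f=-2r\Psi e_r$ in the unit disc. Its boundary values have the form $q_*\cos2\vartheta$.

If $(w,q)$ solves the Stokes system with force $f$ and no slip in a domain $E$, and $V$ is a Stokes flow without force in $E$, then
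\begin{equation}\label{eq:recip}
\int_Ef\cdot V=\int_{\partial E}(q\nu-\partial_\nu w)\cdot V .
\end{equation}
We take the flow with stream function $(r^2-\frac12r^4)\sin2\vartheta$. It has $V\cdot e_r=(2r-r^3)\cos2\vartheta$ and is normal on the unit circle, whereas $\partial_\nu w$ is tangential. We obtain
\[
q_*=\frac1{24}\int_0^1r^5(1-r^2)(3-r^2)(2-r^2)\,dr>0 .
\]
The difference in question equals $2\epsilon q_*+O(\epsilon^2)$.
\end{proof}

Fix such an ellipse, with semi-axes $a_1>a_2$ and $a_1/a_2$ close to one. Let $E_0$ be a copy centered at $0$ with horizontal major axis. Let $E_1$ be a copy centered at $(a_1+a_2,0)$ with vertical major axis. Put $E_{j+2}=E_j+(a_1+a_2)(1,1)$ for $j\in\mathbb Z$. A major vertex $x_j$ of $E_j$ is then a minor vertex of $E_{j+1}$, and the closures have no further intersections. For small $\rho>0$ we fill the tips of the two cusps at each $x_j$ and round them off. This gives a smooth, periodic, simply connected strip $S_\rho$ with
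\[
\bigcup_j\big(E_j\cup B_\rho(x_j)\big)\subset S_\rho\subset\bigcup_j\big(E_j\cup B_{2\rho}(x_j)\big).
\]
Let $U_\rho$ and $\Theta_\rho$ be the periodic analogues of $U$ and $\Theta$ in $S_\rho$. Consider the periodic no-slip Stokes flow of zero flux with force $\frac32\Theta_\rho\nabla U_\rho$. Its pressure increases by a real constant $\gamma_\rho$ over each period.

\begin{lemma}\label{lem:gamma}
For small $\rho$ we have $\gamma_\rho\ne0$.
\end{lemma}

\begin{proof}
Norms and integrals refer to one period. Let $V$ minimize $\|\nabla V\|$ among the periodic solenoidal fields of flux one which vanish on $\partial S_\rho$. It is a Stokes flow, and testing with it gives $\gamma_\rho=\frac32\int\Theta_\rho\nabla U_\rho\cdot V$. There is a competitor whose gradient is bounded by $C(\rho+|x-x_j|)^{-2}$ near $x_j$. Hence $\|\nabla V\|\le C/\rho$.

A function $g\in H^1$ which vanishes on $\partial S_\rho$ vanishes on $\partial E_j$ outside the discs of radius $2\rho$ about the contact points. By scaling, the Poincar\'e and trace inequalities in the discs of radius $3\rho$ give
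\begin{equation}\label{eq:neck}
\|g\|_{L_2(B_{2\rho}(x_j))}+\rho^{1/2}\|g\|_{L_2(\partial E_j)}+\|g\|_{L_1(\partial E_j)}\le C\rho\|\nabla g\| .
\end{equation}
Let $U$ and $\Theta$ denote the functions belonging to the single ellipses, extended by zero. For $g=U_\rho-U$ we have
\[
\|\nabla g\|^2=\int_{S_\rho\setminus\bigcup E_j}g-\sum_{j=0,1}\int_{\partial E_j}g\,\partial_\nu U\le C\rho\|\nabla g\| .
\]
The same argument gives $\|\nabla(\Theta_\rho-\Theta)\|\le C\rho$. The functions $U_\rho$ and $\Theta_\rho$ are uniformly bounded by the maximum principle. Thus $\|\Theta_\rho\nabla U_\rho-\Theta\nabla U\|\le C\rho$.

Now apply \eqref{eq:recip} in $E_j$ with arbitrary $f\in L_2(E_j)$. By the $H^2$-estimate for the Stokes system, $\|V\|_{L_2(E_j)}\le C\|V\|_{L_2(\partial E_j)}$. With \eqref{eq:neck} we conclude $\|V\|\le C\rho^{-1/2}$. Using \eqref{eq:recip} once more, with the solution of \eqref{eq:ellStokes}, we arrive at
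\[
\tfrac23\gamma_\rho=\sum_{j=0,1}\int_{\partial E_j}(q\nu-\partial_\nu w)\cdot V+O(\rho^{1/2}).
\]
On $\partial E_j$ the field $V$ is bounded in $L_1$ by \eqref{eq:neck}. It is supported within distance $2\rho$ of $x_j$ and $x_{j-1}$, with outward fluxes $1$ and $-1$, respectively. At the vertices $\partial_\nu w=0$, since this vector is tangential and $w$ is symmetric with respect to both axes. Therefore $\frac23\gamma_\rho$ tends to twice the difference from Lemma~\ref{lem:ellipse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Fix $\rho$ with $\gamma=\gamma_\rho\ne0$. Let $\Sigma_N\subset S_\rho$ consist of $E_1,\dots,E_{2N}$ and the necks between them. This is a cross-section. From now on $U$ and $\Theta$ belong to $\Sigma_N$, and all constants are independent of $N$.

\emph{Step 1: Reduction to an equation for $q$.}
Let $q\in C(\overline{\Sigma_N})$ and let $|\zeta|$ be small. Let $\phi=\mathcal G_\zeta q$ solve the first equation of \eqref{eq:adj}. Then solve $(\zeta U-\Delta)w+\nabla\pi=-\phi\nabla U$, $\Div w=0$ with no slip, and put $\cM_\zeta q=\nabla\pi$. The system \eqref{eq:adj} is equivalent to
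\begin{equation}\label{eq:q}
\nabla q=\zeta\cM_\zeta q .
\end{equation}
Here $w=\nabla^\perp\psi$, where $\psi\in H^2_0$ solves a perturbed biharmonic equation. All $\Sigma_N$ lie in a fixed straight strip, so Poincar\'e's inequality holds uniformly. We may therefore use weights of small exponential rate in the energy estimates for $\phi$ and $\psi$. Local regularity then gives $\mu>0$ with
\begin{equation}\label{eq:local}
|\mathcal G_\zeta q(x)|+|\cM_\zeta q(x)|\le C\sup_{y}e^{-\mu|x-y|}|q(y)| .
\end{equation}
Both operators are holomorphic in $\zeta$, so their $\zeta$-derivatives satisfy the same estimate.

Fix $x_*\in\partial E_1\cap\partial S_\rho$. Put $q_1=-U^2/2$. Let $q_2$ be the Stokes pressure of the force $\frac32\Theta\nabla U$ with $q_2(x_*)=0$. We have $\mathcal G_01=U$, and the force $-U\nabla U$ is a gradient. Consequently,
\begin{equation}\label{eq:hier}
\cM_01=\nabla q_1,\qquad \cM_0q_1+\partial_\zeta\cM_\zeta|_{\zeta=0}1=\nabla q_2 .
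\end{equation}
In particular $\nabla q_2$ is uniformly bounded. The weighted estimates also show that bounded solutions in $S_\rho$ are unique. By compactness, $U$, $\Theta$ and $\nabla q_2$ thus approach their periodic analogues far from the two ends. Hence $q_2=\gamma j+o(N)$ on the $j$-th period, uniformly in $j$.

\emph{Step 2: Solution of \eqref{eq:q}.}
Let $\zeta=z/\sqrt N$ with $z$ in a fixed disc, on which the constants may depend. The function
\[
e=(1+\zeta q_1)\exp(\zeta^2q_2)
\]
and its reciprocal are bounded for large $N$. The exponential factor changes by at most $C|\zeta|^2(1+|x-y|)$ between two points $x$ and $y$. So \eqref{eq:local} and \eqref{eq:hier} give
\[
\|\nabla e-\zeta\cM_\zeta e\|_\infty\le C|\zeta|^3 .
\]
If $q=e\,d$ solves \eqref{eq:q}, then
\[
e(x)\nabla d(x)=\zeta\cM_\zeta\big(e\,(d-d(x))\big)(x)+d(x)\,(\zeta\cM_\zeta e-\nabla e)(x).
\]
Therefore $\|\nabla d\|_\infty\le C|\zeta|\|\nabla d\|_\infty+C|\zeta|^3\|d\|_\infty$. The intrinsic diameter of $\Sigma_N$ is at most $CN$. For large $N$ it follows that
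\[
\|d-d(x_*)\|_\infty\le CN^{-1/2}\|d\|_\infty .
\]
In particular, $q(x_*)=0$ implies $q=0$. The map $q\mapsto\pi-\pi(x_*)$ is compact on $C(\overline{\Sigma_N})$. By the Fredholm alternative, \eqref{eq:q} has a unique solution with $q(x_*)=1$. It is holomorphic in $z$ and equals $e+O(N^{-1/2})$.

\emph{Step 3: Zeros of the mean value.}
By \eqref{eq:local} the corresponding function $\phi\ne0$ equals $U\exp(\zeta^2q_2)+O(N^{-1/2})$. Let $I_0>0$ be the integral of $U_\rho$ over one period. Then
\[
\frac1N\int_{\Sigma_N}\phi\;\longrightarrow\;I_0\int_0^1e^{\gamma z^2t}\,dt\qquad(N\to\infty),
\]
locally uniformly in $z$. The limit vanishes whenever $\gamma z^2\in2\pi i\mathbb Z\setminus\{0\}$, hence at infinitely many points with $\arg z=\pm\pi/4$. By Hurwitz's theorem, for large $N$ the function $\int\phi$ has at least $l$ distinct zeros with $\Real\zeta>0$. Each of them is a zero of $D(\cdot,0)$.
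\end{proof}

\section{The index: Proof of Theorem~\ref{thm:index}}\label{sec:index}

\begin{proof}[Proof of {\upshape(i)}]
The operator $\cB_u$ maps $\cV$ boundedly to $L_2$. The operators $I+\cS\cB_u$ on $X$ and on $\cV$, and $I+\cB_u\cS$ on $L_2(\Omega)^3$, are simultaneously Fredholm and have the same index. We treat the last one. If $u$ changes by an element of $X$, then $\cB_u\cS$ changes by a compact operator. So let $u=\Phi a$.

Let $\cS_\pm$, $\cB_\pm$ be the operators for the Poiseuille flows in $\Sigma_\pm\times\RR$, and $1_\pm$ the characteristic functions of $\Omega_\pm$. We claim that
\begin{equation}\label{eq:compact}
\cB_u\cS-\sum_\pm1_\pm\cB_\pm\cS_\pm1_\pm\quad\text{is compact.}
\end{equation}
Let $f_j\to0$ weakly in $L_2$. Then $y_j^\pm=\cS_\pm1_\pm f_j\to0$ in $H^1$ on bounded sets. Choose cut-off functions $\omega_\pm$ supported in $\RR_\pm$ and equal to one near $\pm\infty$. Put $y_j=\sum_\pm\Lambda_{\omega_\pm}y_j^\pm\in\cV$. By Rellich's theorem we have, uniformly for $\phi$ in the unit ball of $\cV$,
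\[
\int\nabla y_j:\nabla\phi=\sum_\pm\int\nabla y_j^\pm:\nabla\Lambda_{\omega_\pm}\phi+o(1)=\int f_j\cdot\phi+o(1).
\]
Thus $\cS f_j-y_j\to0$ in $H^1$. Since also $\cB_uy_j-\sum_\pm1_\pm\cB_\pm y_j^\pm\to0$ in $L_2$, the claim follows.

By \eqref{eq:compact}, $I+\cB_u\cS$ is a compact perturbation of the direct sum of an identity and two Wiener-Hopf operators. Their symbols are the functions $I+M$ of Lemma~\ref{lem:symbol}. We use the theorem of Gohberg and Kre\u{\i}n \cite{GK58}: a Wiener-Hopf operator on $\RR_\pm$ whose matrix symbol is continuous, invertible and tends to $I$ at infinity is Fredholm, and its index is $\pm$ the winding number of the determinant. (The sign corresponds to our convention that $\partial_3$ has symbol $ik$.) The theorem extends to our symbols, with $\det_3$, because $M$ is the uniform limit in $\mathfrak S_3$ of its compressions to finite-dimensional subspaces. This proves the index formula.
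\end{proof}

\begin{proof}[Proof of {\upshape(ii)}]
Let $K$ be as in Theorem~\ref{thm:large}. Let $\mathcal N$ be the set of $m\ge0$ for which $D(\zeta,m)$ and $D(-\zeta,m)$ have a common zero $\zeta$. It contains every $m$ for which $D(\cdot,m)$ has a purely imaginary zero. We first show that $\mathcal N$ is finite.

All common zeros satisfy $|\zeta|<K$. By Lemma~\ref{lem:symbol}(i), $\mathcal N$ is therefore bounded. Given $m_*\ge0$, choose $K'\ge K$ such that $D(\cdot,m_*)$ has no zero of modulus $K'$. For $m$ near $m_*$, the zeros in $|\zeta|<K'$ are the roots of a monic polynomial $P_m(\zeta)$ whose coefficients are holomorphic in $m$. Near $m_*$, the set $\mathcal N$ consists of the nonnegative zeros of the resultant of $P_m(\zeta)$ and $P_m(-\zeta)$. So the set of accumulation points of $\mathcal N$ is open and closed in $[0,\infty)$. Being bounded, it is empty.

Choose $m_1>0$ with $\mathcal N\cap(0,m_1]=\emptyset$. The number of zeros of $D(\cdot,m)$ in $\Real\zeta>0$, counted with multiplicity, is then constant for $0<m\le m_1$. We call it $n(\Sigma)$. By Hurwitz's theorem it is not smaller than the corresponding number for $m=0$.

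Now let $G>K/\sqrt{m_1}$. Then $D(ikG,k^2)\ne0$ for all real $k$: either $|kG|\ge K$, or $0<k^2\le m_1$, or $k=0$. For $R\ge K/G$ consider the loop consisting of the path $(ikG,k^2)$, $-R\le k\le R$, followed by the right semicircle $|\zeta|=GR$ at $m=R^2$. By Theorem~\ref{thm:large}, $D$ has no zero on these loops, so its winding number along them does not depend on $R$. As $R\to\infty$ this number equals $\wind(\Sigma,\Phi)$, by Lemma~\ref{lem:symbol}(i). For $R=K/G$ we can move $m$ linearly from $k^2$ to $R^2$ along the first part of the loop, without meeting a zero. The loop becomes the clockwise oriented boundary of the half disc $\{|\zeta|<K,\ \Real\zeta>0\}$ at $m=R^2$. The argument principle gives $\wind(\Sigma,\Phi)=-n(\Sigma)$.
\end{proof}

\section{Generic walls: Proof of Theorem~\ref{thm:generic}}\label{sec:generic}

We begin by showing that all solutions belong to the class in which the index was computed.

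\begin{lemma}\label{lem:decay}
If $(\Sigma_\pm,\Phi)$ are nonresonant, every solution of Leray's problem belongs to $\Phi a+X$.
\end{lemma}

\begin{proof}
Consider $y=u-u_+$ in $\Omega_+$; the other end is treated alike. This field is bounded and has zero flux. By local estimates $\nabla y$ is bounded for large $x_3$. Nonresonance means that the linearization $L_+:\cV\to\cV'$ at $u_+$ in the full cylinder is invertible.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $\omega=\chi(x_3-R)e^{-\epsilon(x_3-R)}$ for large $R$ and $0<\epsilon<1$. For $x_3>R+1$ we have $|\omega'|+|\omega''|\le2\epsilon\omega$. For $\phi$ in the unit ball of $\cV$, \eqref{eq:cut} therefore gives
\[
\langle L_+\Lambda_\omega y,\phi\rangle=-\int(y\cdot\nabla)y\cdot\Lambda_\omega\phi+O\big(C_R+\epsilon\|\omega y\|_{H^1}\big),
\]
with $C_R$ independent of $\epsilon$. Consequently,
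\[
\|\omega y\|_{H^1}\le C_R'+C\Big(\epsilon+\sup_{x_3>R}|y|\Big)\|\omega y\|_{H^1}.
\]
We fix $R$ so large that the last term can be absorbed for small $\epsilon$, and let $\epsilon\to0$. Thus $y\in H^1$. Then $y\in H^2$ by local regularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
\emph{Step 1: Fixing the domain.}
Let $T_\xi=I+\xi$, and let $P_\xi y=(DT_\xi\,y/\det DT_\xi)\circ T_\xi^{-1}$ be the Piola transform. It preserves solenoidality, flux and zero boundary values. For $y\in X$ put $u=P_\xi(\Phi a+y)$, and define $F(y,\Phi,\xi)\in L_{2,\sigma}(\Omega)$ by
\[
\langle F,\phi\rangle=\int_{\Omega_\xi}\big(-\Delta u+(u\cdot\nabla)u\big)\cdot P_\xi\phi,\qquad\phi\in C^\infty_{c,\sigma}(\Omega).
\]
A change of variables shows that $F$ is $C^1$ for $\Phi\in\mathcal I$ and $\xi\in\overline Y$ with $\|\nabla\xi\|_\infty<1/2$. By Lemma~\ref{lem:decay}, every solution of Leray's problem in $\Omega_\xi$, $\xi\in Y_1$, yields a zero of $F$. There $D_yF$ is equivalent to $L_u$ on $\Omega_\xi$, so its index is at most $-2$. The adjoint is
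\[
L_u^*w=\mathbb P\Big(-\Delta w-(u\cdot\nabla)w-\sum_ju^j\nabla w^j\Big).
\]
Elements of the kernels of $L_u$ and $L_u^*$ are smooth up to the boundary. Lemma~\ref{lem:uc} applies to $u$. It also applies to $w\in\ker L_u^*$, since $\sum u^j\nabla w^j+\sum w^j\nabla u^j$ is a gradient.

Put $\Gamma=B\cap\partial\Omega_\xi$. For $\eta\in C_c^\infty(\Gamma)$ choose $\dot\xi\in Y$, linearly in $\eta$, with $\dot\xi\circ T_\xi^{-1}=\eta\nu$ on $\partial\Omega_\xi$. Suppose the derivative of $F$ in a direction $(\dot y,0,\dot\xi)$ vanishes. Then the corresponding variation $\dot u\in H^2(\Omega_\xi)^3$ of $u$, taken at fixed points of space, is solenoidal and satisfies
\begin{equation}\label{eq:udot}
-\Delta\dot u+\cB_u\dot u+\nabla\dot p=0\ \text{ in }\Omega_\xi,\qquad\dot u=-\eta\,\partial_\nu u\ \text{ on }\partial\Omega_\xi .
\end{equation}
The variation of the test function does not contribute, because $-\Delta u+(u\cdot\nabla)u$ is a gradient. Since $\partial_\nu u$ is tangential, Green's formula gives
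\begin{equation}\label{eq:first}
\int_\Gamma\eta\,\partial_\nu u\cdot\partial_\nu w=0\qquad\text{for all }w\in\ker L_u^* .
\end{equation}
Suppose that $\partial_\nu u\cdot\partial_\nu w\not\equiv0$ on $\Gamma$ for every nonzero $w\in\ker L_u^*$. Then \eqref{eq:first} imposes $\dim\ker L_u^*\ge\dim\ker L_u+2$ independent conditions on $\eta$. So the zero of $F$ is overdetermined in the sense of Lemma~\ref{lem:meager}.

\emph{Step 2: Extended systems.}
Otherwise there is a nonzero $w\in\ker L_u^*$ with $\partial_\nu u\cdot\partial_\nu w\equiv0$ on $\Gamma$. Fix a countable base of small discs for the topology of $B\cap\partial\Omega$. For one of its members $\Gamma_0$, one of the following holds on $\Gamma'=T_\xi(\Gamma_0)$:
\begin{enumerate}[(a)]
\item $\partial_\nu u\equiv0$;
\item $\partial_\nu w\equiv0$;
\item $\partial_\nu u$ and $\partial_\nu w$ vanish nowhere.
\end{enumerate}
Accordingly, let $F_1\in L_1(\Gamma_0)$ be the pull-back by $T_\xi$ of the trace of $\nabla u$, of $\nabla w$, or of $\nabla u:\nabla w$. Write $w=P_\xi y^*$ with $y^*\in X$, and let $F^*$ be the pull-back of $L_u^*w$, defined like $F$. In this way we obtain countably many $C^1$-maps $(F,F^*,F_1)$ of $(x,\Phi,\xi)$, where $x=(y,y^*)$. Our solution yields a zero of one of them. There $D_x(F,F^*)$ is triangular with Fredholm diagonal. Hence $D_x(F,F^*,F_1)$ has closed range and finite-dimensional kernel.

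We claim that the space $\mathcal A$ of Lemma~\ref{lem:meager} has infinite codimension. Then this zero is overdetermined as well, and the lemma proves the theorem.

Assume the contrary. Then, for all $\eta$ in a subspace $\mathcal A'\subset C_c^\infty(\Gamma')$ of finite codimension, there are solenoidal $\dot u,\dot w\in H^2$ for which the derivative of $F_1$ vanishes, \eqref{eq:udot} holds, and
\begin{equation}\label{eq:wdot}
\begin{gathered}
-\Delta\dot w+\nabla\dot q=(u\cdot\nabla)\dot w+(\dot u\cdot\nabla)w+\sum_j\big(u^j\nabla\dot w^j+\dot u^j\nabla w^j\big)\ \text{ in }\Omega_\xi,\\
\dot w=-\eta\,\partial_\nu w\ \text{ on }\partial\Omega_\xi .
\end{gathered}
\end{equation}
After reducing $\mathcal A'$ by finitely many conditions, we may assume that $\dot u\perp\ker L_u$ and $\dot w\perp\ker L_u^*$ in $L_2$. We subtract solenoidal extensions of the tangential boundary values and use the Fredholm property on $\cV$. This gives
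\begin{equation}\label{eq:half}
\|\dot u\|_{H^1}+\|\dot w\|_{H^1}\le C\|\eta\|_{H^{1/2}}\qquad(\eta\in\mathcal A').
\end{equation}

\emph{Step 3: Cases {\upshape(a)} and {\upshape(b)}.}
In case (a), $\dot u$ vanishes on the boundary. So it belongs to $\ker L_u$ and is zero. The linearized constraint then reads $\eta\,\partial_\nu^2u=0$ for all $\eta\in\mathcal A'$. Every open subset of $\Gamma'$ supports a nonzero element of $\mathcal A'$, so $\partial_\nu^2u=0$ on $\Gamma'$. By Lemma~\ref{lem:uc} we get $u=0$, although $\Phi>0$.

In case (b), $\dot w$ vanishes on the boundary. By \eqref{eq:wdot}, \eqref{eq:half} and local regularity, its $H^3$-norm in $B\cap\Omega_\xi$ is at most $C\|\eta\|_{H^{1/2}}$. The constraint reads $\partial_\nu\dot w=-\eta\,\partial_\nu^2w$ on $\Gamma'$. Suppose $\partial_\nu^2w\ne0$ on a closed disc in $\Gamma'$. Then $\|\eta\|_{H^{3/2}}\le C\|\eta\|_{H^{1/2}}$ for all $\eta\in\mathcal A'$ supported in this disc. These functions form an infinite-dimensional space, which contradicts Rellich's theorem. So $\partial_\nu^2w=0$ on $\Gamma'$, and Lemma~\ref{lem:uc} gives the contradiction $w=0$.

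\emph{Step 4: Case {\upshape(c)}.}
Here the constraint reads
\begin{equation}\label{eq:second}
\partial_\nu w\cdot\partial_\nu\dot u+\partial_\nu u\cdot\partial_\nu\dot w=-\eta\,\partial_\nu(\nabla u:\nabla w)\quad\text{on }\Gamma'.
\end{equation}
Choose coordinates such that $0\in\Gamma'$ with tangent plane $\{x_3=0\}$ and inner normal $e_3$. The vectors $b_1=\partial_\nu u(0)$ and $b_2=\partial_\nu w(0)$ are nonzero, tangential and orthogonal. Fix a subspace of $C_c^\infty(\RR^2)$ of finite dimension larger than the codimension of $\mathcal A'$. For each small $r>0$ it contains a unit vector $g_r$ such that $\eta_r(x)=g_r(x'/r)$ belongs to $\mathcal A'$. Along a sequence $r\to0$ we have $g_r\to g\ne0$.

Since $\|\eta_r\|_{H^{1/2}}\le Cr^{1/2}$, estimate \eqref{eq:half} shows that the rescaled fields $\dot u(rx)$ and $\dot w(rx)$ have bounded Dirichlet integrals and bounded $L_6$-norms. They solve Stokes systems whose right-hand sides tend to zero in $L_{2,\rm loc}$. So they are locally bounded in $H^2$ up to the boundary. A subsequence converges to the Stokes flows $w_1$, $w_2$ in the half space with finite Dirichlet integrals and boundary values $-gb_1$, $-gb_2$. From \eqref{eq:second} we obtain
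\[
b_2\cdot\partial_3w_1+b_1\cdot\partial_3w_2=0\quad\text{on }\{x_3=0\}.
\]
After tangential Fourier transform, with dual variable $\kappa\in\RR^2$, the tangential part of $\partial_3w_j$ on the boundary is $\widehat g\,\big(|\kappa|b_j+|\kappa|^{-1}(\kappa\cdot b_j)\kappa\big)$. Since $b_1\cdot b_2=0$, this yields $(\kappa\cdot b_1)(\kappa\cdot b_2)\,\widehat g(\kappa)=0$ for almost all $\kappa$. Thus $g=0$, a contradiction.
\end{proof}

\section{The Navier-Stokes equations: Proof of Theorems~\ref{thm:main} and \ref{thm:straight}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:chain} and \ref{thm:index}(ii) there is a cross-section $\Sigma_+$ with $n(\Sigma_+)\ge n(\Sigma_-)+2$. Let $\Phi_0=\max\{\Phi_{\Sigma_-},\Phi_{\Sigma_+}\}$. For $\Phi>\Phi_0$ both pairs $(\Sigma_\pm,\Phi)$ are nonresonant, and
\[
\wind(\Sigma_+,\Phi)-\wind(\Sigma_-,\Phi)=n(\Sigma_-)-n(\Sigma_+)\le-2 .
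\]
Theorem~\ref{thm:generic} with $\mathcal I=(\Phi_0,\infty)$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:straight}]
We use two results of \cite{LS80}. First, in every pipe and for every flux, the first three equations of \eqref{eq:Leray} have a solution whose Dirichlet integrals over pieces of unit length are bounded. Second, in a straight cylinder and for small flux, the Poiseuille flow is the only solution of this kind.

Take $\Sigma_+=\Sigma$, and let $\Sigma_-$ be a disc of large radius $R$. By scaling, flux $\Phi$ in this disc corresponds to flux $\Phi/R$ in the unit disc. So the uniqueness result applies to $\Sigma_-$. Moreover, for fluxes near $\Phi$ the inlet is nonresonant with winding number zero. By Theorem~\ref{thm:generic} there is a pipe with these cross-sections in which Leray's problem with flux $\Phi$ has no solution.

Let $u$ be the solution from \cite{LS80} in this pipe. By local regularity all its derivatives are bounded. Hence every sequence of translates along an end has a subsequence converging in $C^\infty_{\rm loc}$ to a bounded solution of flux $\Phi$ in the corresponding straight cylinder. In the inlet all these limits equal $u_-$. If in the outlet all limits were equal to $u_+$, then $u$ would solve Leray's problem. So one of them is not the Poiseuille flow.
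\end{proof}

\end{document}
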